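# Random even subgraphs and a 16/11 bound for half-integral TSP

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\frac{16}{11}x$ is a convex combination of tours for every half-integral point $x$ of the subtour polytope. The best previous factor was $1.49776$. We also improve the theorem of Haddadan and Newman on $\theta$-cyclic points for every $\theta$, and we lower their factor for $\frac23$-uniform points from $\frac{17}{12}$ to $\frac{27}{20}$. The main tool is a monotonicity inequality for the number of components of a uniformly random even subgraph.

## 1. Introduction

Let SEP be the set of $x\in[0,1]^{E(K_n)}$ with $x(\delta(v))=2$ for all vertices $v$ and $x(\delta(X))\ge2$ for all nonempty proper vertex sets $X$. A *tour* is a connected spanning multigraph with even degrees, and TSP is the convex hull of the incidence vectors of tours. Two copies of any edge can be added to a tour. Hence $y\in\mathrm{TSP}$ whenever some random tour uses each edge $e$ at most $y_e$ times in expectation.

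For $0<\theta\le\frac12$, a point $x\in\mathrm{SEP}$ is *$\theta$-cyclic* if its values lie in $\{0,\theta,1-\theta,1\}$, its support is subcubic, and every vertex meets an edge of value 1. It is *$\frac23$-uniform* if its values lie in $\{0,\frac23\}$. The support is then cubic and 3-edge-connected.

### Previous results

Wolsey [18] proved that $\frac32x\in\mathrm{TSP}$ for all $x\in\mathrm{SEP}$. The factor $\frac43$ is conjectured, but for general $x$ the known improvements are minuscule [7, 13]. More is known for three classes.

- **Cyclic points.** The main theorem of Haddadan and Newman [8] gives $y\in\mathrm{TSP}$, where $y_e=\frac32-\frac\theta{10}$ on edges of value 1 and $y_e=\frac32x_e$ elsewhere.
- **Half-integral points.** These are conjectured to be the worst case for the integrality gap [17]. Following [12] and [6], Klein and Taziki [14] obtained the factor $1.49776$, which is reported as the best known in [11]. Jin, Klein and Williamson [10] obtained $\frac43$ for the subclass of cycle cut instances.
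- **$\frac23$-uniform points.** The factor $\frac{27}{19}$ of [9] was improved to $\frac{17}{12}$ in [8]. To my knowledge this has not been improved since.

### New results

**Theorem 1.** *Let $x\in\mathrm{SEP}$ be half-integral and let $\frac3{11}\le t\le1$. Then $y\in\mathrm{TSP}$, where*
$$y_e=\tfrac32-\tfrac t6\quad\text{if }x_e=1,\qquad y_e=\left(\tfrac{11}8+\tfrac{7t}{24}\right)x_e\quad\text{otherwise.}$$
*In particular, $t=\frac3{11}$ gives $\frac{16}{11}x\in\mathrm{TSP}$, and $\frac{16}{11}<1.4546$.*

**Theorem 2.** *Let $x$ be $\theta$-cyclic. Put $y_e=\frac32-s(\theta)$ if $x_e=1$ and $y_e=\frac32x_e$ otherwise, where*
$$s(\theta)=\frac{\theta(1-2\theta)}2\quad(0<\theta\le\tfrac13),\qquad s(\theta)=\frac{1+4\theta}{42}\quad(\tfrac13\le\theta\le\tfrac12).$$
*Then $y\in\mathrm{TSP}$.*

Here $s(\theta)\ge\theta/7$ for all $\theta$, and $s(\theta)\sim\theta/2$ as $\theta\to0$. The saving in [8] is $\theta/10$.

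**Theorem 3.** *Every 3-edge-connected cubic graph has a random tour using each edge at most $\frac9{10}$ times in expectation. Thus $\frac{27}{20}x\in\mathrm{TSP}$ for every $\frac23$-uniform point $x$.*

In this normalization the previous bound was $\frac{17}{18}$, and the conjectured bound is $\frac89$. We do not settle that conjecture, nor the question in [8] of whether one can take $s=\frac16$.

### Method and credit

For Theorems 1 and 3 we sample an even subgraph and connect its components with doubled edges, as is done with 2-factors in [9]. We mix two distributions. The uniform even subgraph has few components, and a biased even subgraph behaves well on small cuts. The main new ingredients are Lemma 5, Proposition 7 and Lemma 10.

Several ideas come from earlier work.

- The decomposition along tight cuts follows [8, 12].
- Parity patterns with bias $\frac23$ on cycle cuts come from [10].
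- Splitting off next to a missing edge is due to Carr and Ravi [3].
- Lemma 8 is in the spirit of Bouchet's reduction of prime graphs [1].
- Section 7 refines the use of rainbow trees in [2, 8].

## 2. Tools

Graphs may have parallel edges. Loops are discarded unless stated otherwise. We write $d(X)=|\delta(X)|$. A *quotient* of a graph is obtained by partitioning its vertices into connected sets and contracting each set. *Splitting off* $zu,zw$ replaces these two edges by $uw$.

We use four standard theorems.

**(T1)** (Edmonds–Johnson [5].) The convex hull of the edge sets whose set of odd-degree vertices is $O$ consists of the $z\in[0,1]^E$ satisfying
$$z(\delta(X)\setminus F)+\sum_{e\in F}(1-z_e)\ge1\qquad\text{whenever }F\subseteq\delta(X)\text{ and }|X\cap O|+|F|\text{ is odd.}$$
In particular, a 3-edge-connected graph has a random even subgraph containing each edge with probability exactly $\frac23$.

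**(T2)** (Lempel–Even–Cederbaum [15].) Given two distinct vertices of a connected graph without a cut vertex, there is a vertex order with these two first and last in which every other vertex has an earlier and a later neighbour.

**(T3)** (Mader [16].) At a vertex of degree at least 4 in a 2-edge-connected graph, some pair of edges can be split off without lowering the edge-connectivity between any two other vertices.

**(T4)** (Matroid intersection [4]; see [2].) Let $x$ lie in the spanning tree polytope, and fix disjoint edge sets, each of $x$-value 1. There is a random spanning tree with marginals $x$ that contains exactly one edge of each set.

### Connecting a random subgraph

For an edge set $P$, let $\kappa(P)$ be the number of components of $(V,P)$ minus one. We write $\kappa^R(P)$ for this quantity in a quotient $R$.

A *connector* for a random $P$ is a jointly distributed edge set $D$ such that $(V,P\cup D)$ is connected. If $P$ is even, then $P$ together with two copies of $D\setminus P$ is a tour. This tour uses $e$ at most $\Pr[e\in P]+2\Pr[e\in D]$ times in expectation.

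**Lemma 4.** *Let $P$ be a random edge set of a connected graph, and let $\eta\ge0$. Suppose $\mathbb E\,\kappa^R(P)\le\eta|E(R)|$ for every quotient $R$ without a cut vertex. Then $P$ has a connector with all marginals at most $\eta$.*

*Proof.* Both sides of the hypothesis are additive over blocks, and a block of a quotient is itself a quotient. So the hypothesis holds for all quotients.

Given costs $c\ge0$, let $R_\lambda$ be obtained by contracting the edges of cost at most $\lambda$. By Kruskal's algorithm, the cheapest set connecting $P$ costs $\int_0^\infty\kappa^{R_\lambda}(P)\,d\lambda$. Its expected cost is at most
$$\eta\int_0^\infty|\{e:c_e>\lambda\}|\,d\lambda=\eta\,c(E).$$
The marginal vectors of connectors form a compact convex set. By the separation theorem, one of them is at most $\eta$ in every coordinate. ∎

Given a vertex order, define
$$\begin{aligned}\psi(v)={}&\tfrac12\Pr[v\text{ is not first and has no }P\text{-edge to an earlier vertex}]\\&+\tfrac12\Pr[v\text{ is not last and has no }P\text{-edge to a later vertex}].\end{aligned}$$
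Counting the first and the last vertex of each component gives
$$\mathbb E\,\kappa(P)\le\sum_v\psi(v).\tag{1}$$

### The uniform even subgraph

The even subgraphs of a connected graph $G$ form a vector space over $\mathbb F_2$ of dimension $|E|-|V|+1$. Let $U=U(G)$ be a uniformly random element. We use three elementary facts.

- If $G-F$ is connected, the edges of $F$ appear in $U$ independently with probability $\frac12$.
- A vertex of degree $i$ is isolated in $U$ with probability at least $2^{1-i}$.
- Passing to a quotient $R$ maps $U(G)$ to $U(R)$, because the map on even subgraphs is linear and surjective.

Put $\bar\kappa(G)=\mathbb E\,\kappa(U)$. If a *root* $r$ is specified, let $\kappa_r(P)$ be the number of components left after deleting $r$, minus one. Put $\bar\kappa_r(G)=\mathbb E\,\kappa_r(U)$.

**Lemma 5 (monotonicity).** *The following statements hold for $\kappa$. They also hold for $\kappa_r$ when $v,w\ne r$.*

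*(a) For $F\subseteq\delta(v)$, we have $\mathbb E[\kappa(U)\mid |U\cap F|\text{ even}]\ge\bar\kappa(G)$. Consequently, splitting off a pair of edges at $v$ does not decrease $\bar\kappa$.*

*(b) Suppose $v,w$ have degrees $i,j\ge3$, are joined by exactly one edge $a$, and $G-v-w$ is connected. Then*
$$\bar\kappa(G)\le\bar\kappa(G-a)-g_{ij},\qquad g_{ij}=2^{1-i}+2^{1-j}-2^{3-i-j}.$$

We will use $g_{33}=\frac38$, $g_{34}=\frac5{16}$ and $g_{44}=\frac7{32}$.

*Proof.* In either version, $\kappa$ counts the components not containing $v$. Let $X$ be such a component, let $E_X$ be the set of edges with an end in $X$, and put $A=U\cap E_X$. Then $A$ has no edge at $v$. Moreover, $A$ is even. In the rooted version, its degree at $r$ is even because all its other degrees are.

Thus $\kappa(U)$ is the sum of the indicators of the events $\mathcal E_{X,A}=\{U\cap E_X=A\}$, taken over all pairs $(X,A)$ that can arise in this way.

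Conditional on $\mathcal E_{X,A}$, the set $U\setminus A$ is uniform in the subspace of even subgraphs avoiding $E_X$. Since $A\cap F=\emptyset$, the parity of $|U\cap F|$ is a linear function on this subspace. Therefore
$$\Pr[\,|U\cap F|\text{ even}\mid\mathcal E_{X,A}]\ge\tfrac12.$$
If $|U\cap F|$ is always even, the inequality in (a) is trivial. Otherwise it is even with probability $\frac12$, and
$$\mathbb E[\kappa(U)\mid |U\cap F|\text{ even}]=2\sum_{X,A}\Pr[\mathcal E_{X,A}]\Pr[\,|U\cap F|\text{ even}\mid\mathcal E_{X,A}]\ge\bar\kappa(G).\tag{2}$$
When $|F|=2$, the conditioned subgraph corresponds to a uniform even subgraph of the graph with $F$ split off. Every component not containing $v$ is preserved by this correspondence. This proves (a).

For (b), take $F=\{a\}$ and note that $a$ is not a bridge. The left side of (2) is $\bar\kappa(G-a)$. Whenever $w\in X$, the conditional probability in the sum equals 1. Hence
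$$\bar\kappa(G-a)-\bar\kappa(G)\ge\Pr[v,w\text{ lie in different components}]\ge\Pr[v\text{ or }w\text{ is isolated in }U].$$
Deleting $v$ and $w$ lowers the dimension by $i+j-3$, so both are isolated with probability $2^{3-i-j}$. Inclusion–exclusion gives (b). ∎

## 3. Cubic graphs: proof of Theorem 3

In a 3-edge-connected cubic graph, two 3-edge cuts never cross. Otherwise submodularity would give each of the four corners a cut of size 3. Each corner would then have odd order, so a side of a 3-edge cut would have even order, which is impossible.

**Lemma 6.** *If $G$ is 3-edge-connected, with $n_o$ vertices of odd degree and $n_e$ of even degree, then $\bar\kappa(G)\le\frac5{16}n_o+\frac14n_e$.*

*Proof.* We use induction on the number of edges. Graphs with at most two vertices are immediate. At a vertex of degree at least 5, apply (T3) and Lemma 5(a). This preserves 3-edge-connectivity and all degree parities.

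At a vertex $v$ of degree 4, split off the pair given by (T3), split off the remaining pair, and delete $v$. The result $G'$ is 3-edge-connected. Keep any new loops for the moment. The two new edges are both absent from $U(G')$ with probability $\frac14$, and only then does restoring $v$ add a component. Lemma 5(a) gives $\bar\kappa(G)\le\bar\kappa(G')+\frac14$.

It remains to treat cubic $G$ with at least four vertices. Such a graph is simple. Choose a minimal $X$ with $|X|\ge2$ and $d(X)=3$, and an edge $a=vw$ inside $X$. By minimality and non-crossing, the only 3-edge cuts containing $a$ are $\delta(v)$ and $\delta(w)$. So deleting $a$ and suppressing $v,w$ gives a 3-edge-connected cubic graph $G'$.

Each subdivision adds $\frac12$ to $\bar\kappa$, so $\bar\kappa(G-a)=\bar\kappa(G')+1$. The graph $G-v-w$ is connected, since only four edges leave it. Lemma 5(b) gives $\bar\kappa(G)\le\bar\kappa(G')+\frac58$, which completes the induction. ∎

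*Proof of Theorem 3.* Let $B$ be a random even subgraph with marginals $\frac23$, given by (T1). It meets each 3-edge cut in 0 or 2 edges, with mean 2, and hence always in 2 edges.

Order a quotient $R$ without a cut vertex as in (T2). For $B$, we have $\psi\le\frac16$ at vertices of degree 3 and $\psi\le\frac13$ at all vertices.

Let $P=B$ with probability $\frac35$, and $P=U(G)$ otherwise. By (1) and Lemma 6, $\mathbb E\,\kappa^R(P)$ is at most the sum of the following contributions over the vertices of $R$.

| Degree | Contribution |
|---|---|
| $3$ | $\frac35\cdot\frac16+\frac25\cdot\frac5{16}=\frac9{40}$ |
| $4$ | $\frac35\cdot\frac13+\frac25\cdot\frac14=\frac{12}{40}$ |
| at least $5$ | $\frac35\cdot\frac13+\frac25\cdot\frac5{16}=\frac{13}{40}$ |

Each contribution is at most $\frac3{40}$ times the degree. So Lemma 4 applies with $\eta=\frac3{20}$. Since $P$ has marginals $\frac35$, the tour uses each edge at most $\frac35+\frac3{10}=\frac9{10}$ times in expectation. ∎

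## 4. Uniform even subgraphs of prime graphs

Call a graph *prime* if it has even degrees, is 4-edge-connected, and every cut with at least two vertices on each side has at least six edges.

A prime 4-regular graph has two vertices, or is the doubled triangle, or is simple with at least five vertices. Indeed, if there are at least four vertices, the two ends of a pair of parallel edges would violate the cut condition.

**Proposition 7.** *Let $Q$ be a prime graph other than the doubled triangle, with a root $r$ of degree 4. Then $\bar\kappa_r(Q)\le\frac3{32}|E(Q-r)|$.*

We first treat 4-regular graphs. A *complete splitting* at $v$ splits off its four edges in two pairs and deletes $v$. A *twin* of $v$ is a neighbour of $v$ adjacent to its other three neighbours.

**Lemma 8.** *Let $Q$ be prime and 4-regular with at least six vertices, and let $v$ be a vertex. All three complete splittings at $v$ are 4-edge-connected. If none is prime, then $v$ has a twin.*

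*Proof.* Consider the splitting with new edges $ab,cd$, and a partition $(X,Y)$ of $V-v$. Unless it separates $\{a,b\}$ from $\{c,d\}$, adding $v$ to a suitable side gives a cut of $Q$ of the same size. In the remaining case, the new cut has size $d_Q(X)-2\ge4$. This proves the first assertion.

It also shows that a non-prime splitting has a *separation*: a partition $(X,Y)$ of $V-v$ separating its two pairs, with $d_Q(X)=d_Q(Y)=6$. Suppose all three splittings have one.

Take two of these separations. Both are cuts of size 4 in $Q-v$. Each of their four corners contains exactly one neighbour of $v$. In $Q-v$, a corner therefore has cut size at least 3, and at least 5 unless it is a singleton. By submodularity, the cut sizes of opposite corners sum to at most 8. So each opposite pair contains a singleton, and one of the two separations has a side with exactly two vertices. These two vertices are adjacent.

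Thus at least two of the three splittings pair two adjacent vertices. These two pairs share a vertex, so we may call them $ac$ and $ad$. Let $X\supseteq\{a,b\}$ be a side of the separation for the splitting $ab,cd$. The edges $av,ac,ad$ leave $X$, so $d_Q(X-a)\le6-3+1=4$. Primality forces equality and $X-a=\{b\}$. Hence $ab$ is an edge, and $a$ is a twin of $v$. ∎

**Lemma 9.** *Let $Q$ be prime and 4-regular with $n\ge5$ vertices, and let $e$ be an edge not incident with the root $r$. Then*
$$\bar\kappa_r(Q-e)\le\tfrac{25}{32}+\tfrac3{16}(n-5).$$

*Proof.* We first describe a step that is valid in any 4-regular 4-edge-connected graph $Q$. Let the edges at $v$ be $e=vu$ and $vw,vy,vz$. Assume that $w\notin\{u,y,z\}$, that $y\ne z$, and that $r\notin\{u,v,w\}$. Put $Q'=Q-v+uw+yz$, and let $e'$ be the new edge $uw$.

Only six edges leave $Q-v-w$, so it is connected. Lemma 5(b) therefore applies to $vw$ in $Q-e$, with degrees 3 and 4. Also, $Q-e-vw$ is $Q'-e'$ with the non-bridge edge $yz$ subdivided. Hence
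$$\bar\kappa_r(Q-e)\le\bar\kappa_r(Q'-e')+\tfrac12-\tfrac5{16}=\bar\kappa_r(Q'-e')+\tfrac3{16}.\tag{3}$$

Now use induction on $n$. If $n=5$, then $Q=K_5$, and the five edges of $Q-r-e$ appear independently with probability $\frac12$. The subsets of sizes $0,1,2,3$ contribute $3,10,10,2$ respectively to the sum of $\kappa_r$. Larger subsets contribute nothing. The mean is $\frac{25}{32}$.

Let $n\ge6$. We can name the ends of $e$ as $u,v$ so that:

1. $r$ is not a twin of $v$;
2. if $r$ is adjacent to $v$, then it is adjacent to $u$.

If some end is not adjacent to $r$, call it $v$. Otherwise condition 2 is automatic. In that case $r$ cannot be a twin of both ends, since $Q$ would then contain a $K_4$, whose cut has only four edges.

Suppose some complete splitting $Q'$ at $v$ is prime, and let it pair $u$ with $w$. Since $Q'$ is simple, $w$ is not adjacent to $u$ in $Q$. So $w\ne r$ by condition 2. Apply (3) and induction.

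Otherwise $v$ has a twin $v'\ne r$. Let $a,b,c$ be their common neighbours. If $u=v'$, choose $a\ne r$ and apply (3) with $w=a$. If $u\ne v'$, take $a=u$ and apply (3) with $w=v'$. In both cases the new edges are $bc$ and a second copy $e'$ of $av'$. The new graph is 4-edge-connected by Lemma 8.

We may assume $b\ne r$. Apply (3) again, at $v'$ with $w=b$. The resulting graph is $Q-v-v'+ab+bc+ca$, with distinguished edge $ab$. It is prime, because each of its cuts extends to a cut of $Q$ of equal size by placing $v,v'$ with the majority of $a,b,c$. It has $n-2\ge4$ vertices, and hence at least five. Induction completes the proof. ∎

*Proof of Proposition 7.* The two-vertex case is trivial. The other cases are treated in order of maximum degree.

**Maximum degree 4.** Take an edge $e=uv$ not incident with $r$. The graph $Q-u-v$ is connected. Lemmas 5(b) and 9 give
$$\bar\kappa_r(Q)\le\tfrac{25}{32}+\tfrac3{16}(n-5)-\tfrac7{32}=\tfrac3{32}(2n-4),$$
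as required.

**Maximum degree 6.** We use induction on the number of vertices of degree 6. Let $z$ be one. It has at most three edges to any one vertex of degree 4. So we can divide its edges into three pairs with no pair going twice to the same vertex of degree 4. Replace $z$ by a triangle $z_1z_2z_3$, attaching one pair to each $z_i$. Call the result $\tilde Q$.

The graph $\tilde Q$ is prime. Cuts that do not divide the triangle are cuts of $Q$. Any other cut has a side $X+z_i$ with $X\subseteq V(Q)-z$. Its size is $d_Q(X)+4-2j$, where $j\le2$ counts the edges from $z_i$ to $X$. If $X\ne\emptyset$, then either $d_Q(X)\ge6$, or $X$ is a single vertex of degree 4 and $j\le1$. In both cases the size is at least 6.

Contracting the triangle lowers $\kappa_r$ by at least the number of isolated $z_i$, less one if all three are isolated. Since $Q-z$ is connected, all three are isolated with probability $2^{-6}$. Hence
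$$\bar\kappa_r(Q)\le\bar\kappa_r(\tilde Q)-\tfrac38+\tfrac1{64}\le\tfrac3{32}\bigl(|E(Q-r)|+3\bigr)-\tfrac{23}{64}\le\tfrac3{32}|E(Q-r)|.$$

**A vertex $z$ of degree at least 8.** By Lemma 5(a) and induction on the number of edges, it suffices to split off a pair at $z$ while preserving primality.

Call $X\subseteq V-z$ *dangerous* if $|X|\ge2$ and $d(X)=6$. Splitting off $zu,zw$ preserves primality unless a dangerous set contains both $u$ and $w$, or $u=w$ has degree 4. By submodularity, the union of dangerous sets $X,Y$ is dangerous whenever $d(X\cap Y)\ge6$.

Suppose $z$ has a neighbour $u$ of degree at least 6. The union of the dangerous sets containing $u$ is empty or dangerous. It receives at most six edges from $z$, so $zu$ has a suitable partner.

Otherwise choose a neighbour $u$ joined to $z$ by the largest number $\mu\le4$ of edges. Distinct maximal dangerous sets containing $u$ meet only in $u$. Let $X$ be one of them, with $j$ edges from $u$ to $X-u$. Then $d(X-u)=2+2j$, so $j\ge1$.

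- If $j=1$, then $X-u$ is a single vertex, and it receives at most $\mu$ edges from $z$.
- If $j\ge2$, then $X-u$ receives at most $2+j\le2j$ edges from $z$.

The numbers $j$ sum to at most $4-\mu$. So at most $\mu+(4-\mu)\max(2,\mu)\le7$ edges of $z$ end in $u$ or in one of these sets. Any other edge at $z$ is a suitable partner for $zu$. ∎

## 5. Biased even subgraphs

Let $v$ have degree 4. A *pairing* $\sigma$ at $v$ divides its edges into two pairs. For an even subgraph $P$, the *bit* $\beta_\sigma$ is the parity of the number of $P$-edges in either pair. The three bits at $v$ sum to zero modulo 2. Any two of them can take arbitrary values, and they determine $P\cap\delta(v)$ up to complementation.

A random even subgraph of a 4-regular graph is *symmetric* if it has the same law as its complement. It is *$\sigma$-biased at $v$* if:

- $\Pr[\beta_\sigma=1]=\frac23$; and
- conditional on either value of $\beta_\sigma$, each other bit at $v$ takes each value with probability at least $\frac13$.

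We use the same terms for laws on the even subsets of $\delta(v)$. If two bits are independent and both have mean $\frac23$, the law is biased for both corresponding pairings.

Under a biased law, each bit is zero with probability at most $\frac23$, and all three are zero with probability at most $\frac29$. For a symmetric biased law it follows that
$$\text{any 1, 2 or 3 given edges at }v\text{ are all absent with probability at most }\tfrac12,\ \tfrac13\text{ or }\tfrac19\text{, respectively.}\tag{4}$$

**Lemma 10 (extension).** *Let $Q$ be prime and 4-regular, with at least three vertices and root $r$. Fix a pairing $\sigma_v$ at each $v\ne r$. There is a pairing $\sigma_r$ such that every symmetric $\sigma_r$-biased law on $\delta(r)$ extends to a symmetric random even subgraph of $Q$ that is $\sigma_v$-biased at every $v$. If $Q$ is the doubled triangle, $\sigma_r$ pairs parallel edges.*

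*Proof.* **The doubled triangle.** Let the vertices be $r,s_1,s_2$. In an even subgraph, the three parallel pairs have a common parity $b=\beta_{\sigma_r}$.

At $s_i$, choose a pairing $\tau_i$ that does not pair parallel edges, taking $\tau_i=\sigma_{s_i}$ if possible. Let $b_i$ be its bit. Fix an edge $f$ between $s_1$ and $s_2$. The pairing $\tau_i$ pairs $f$ with an edge $f_i$ from $r$. So $b'=b_1+b_2$ is the parity on $\{f_1,f_2\}$, which is another bit at $r$. Given the chosen edges at $r$, any $b_1,b_2$ with sum $b'$ determine an even extension.

Put $\pi=\Pr[b'=1\mid b]\in[\frac13,\frac23]$.

- If $b'=1$, choose $(b_1,b_2)$ uniformly from $(1,0)$ and $(0,1)$.
- If $b'=0$, choose $(1,1)$ with probability $(\frac23-\frac\pi2)/(1-\pi)\in[0,1]$, and choose $(0,0)$ otherwise.

Each $b_i$ has mean $\frac23$ and is independent of $b$. So the law is $\sigma_{s_i}$-biased at $s_i$. The rule depends only on bits, and hence preserves symmetry.

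**Simple $Q$.** Following the given pairings links the four edges at $r$ in two pairs. Let this be $\sigma_r$. The pairings now divide $E(Q)$ into closed trails, and $r$ lies on two different trails.

As long as some trail passes twice through a vertex, *switch* the pairing at that vertex so that the trail splits into two. No vertex is switched twice, and $r$ is never switched. Let $\tau_v$ denote the final pairings.

Form a loopless graph $\Gamma$ whose vertices are the final trails. Each vertex of $Q$ gives an edge of $\Gamma$ joining its two trails. The switched vertices together with $r$ form a forest $\Phi$ in $\Gamma$. Indeed, undoing the switches in reverse order merges two different trails each time, and afterwards $r$ still joins two different trails.

We claim that $\Gamma$ is 3-edge-connected. A cut of size at most 2 would partition $E(Q)$ into two nonempty even subgraphs sharing at most two vertices. Each subgraph has at least three vertices, since $Q$ is simple. So each has a nonempty set of unshared vertices, and this set has cut size at most 4 in $Q$. Primality makes both sets singletons. Then $Q$ has at most four vertices, a contradiction.

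By (T1), choose a random even subgraph $Z$ of $\Gamma$ with marginals $\frac23$, and regard it as a set of vertices of $Q$. Each trail $C$ passes through an even number of vertices of $Z$. We can therefore label its edges "in" and "out" so that the label changes exactly at the vertices of $Z$. There are two complementary ways to do this, which we index by $\omega(C)\in\mathbb F_2$. For every $\omega$, the "in" edges form an even subgraph of $Q$ in which $\beta_{\tau_v}=1$ exactly when $v\in Z$.

Fix a second bit $c_v$ at each vertex, taking $c_v=\beta_{\sigma_v}$ at switched vertices. If $v$ joins the trails $C$ and $C'$, then
$$c_v=\omega(C)+\omega(C')+\text{a constant depending on }v\text{ and }Z.$$
Thus $\omega$ is specified by arbitrary values of $c_v$ for $v\in\Phi$, together with the value of $\omega$ at one trail in each component of $(V(\Gamma),\Phi)$. Given $Z$, choose these values independently as follows.

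- At a switched vertex, $c_v$ has mean $\frac23$.
- The bit $c_r$ has its prescribed conditional law given $\beta_{\sigma_r}$.
- The remaining values are uniform.

The resulting subgraph is symmetric and has the prescribed law at $r$. At a switched vertex, $\beta_{\sigma_v}$ and $\beta_{\tau_v}$ are independent with mean $\frac23$.

At any $v\notin\Phi$, we have $\sigma_v=\tau_v$, so $\beta_{\sigma_v}$ has mean $\frac23$. Given $Z$, the bit $c_v$ is a constant plus a nonempty sum of the independent bits just chosen. Each summand takes each value with probability at least $\frac13$, and so the same holds for $c_v$. ∎

**Lemma 11.** *Let $Q$ be simple, prime and 4-regular, with root $r$. Let $B$ be symmetric and biased at every vertex. Then $\mathbb E\,\kappa^R(B)\le\frac16|E(R)|$ for every quotient $R$ of $Q-r$ without a cut vertex.*

*Proof.* Assume $R$ has at least two vertices, and identify them with vertex sets $X$ of $Q$. Every non-singleton $X$ has $d_Q(X)\ge6$.

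Call $X$ *special* if it is a single neighbour of $r$. There are at most four special sets. Order $R$ as in (T2), choosing special sets as the two ends as far as possible. At most two special sets are then interior. Symmetry and (4) give the following bounds.

| Set $X$ | Bound on $\psi(X)$ | Bound on $\psi(X)-d_Q(X)/12$ |
|---|---|---|
| End, singleton | $\frac1{18}$ | $-\frac14$ |
| End, non-singleton | $\frac14$ | $-\frac14$ |
| Interior, special | $\frac12(\frac12+\frac13)$ | $\frac1{12}$ |
| Interior, other singleton | $\max\{\frac13,\frac12(\frac12+\frac19)\}$ | $0$ |
| Interior, non-singleton | $\frac12$ | $0$ |

Since $\sum_Xd_Q(X)=2|E(R)|+4$, inequality (1) gives
$$\mathbb E\,\kappa^R(B)\le\frac{2|E(R)|+4}{12}-\frac12+\frac16=\frac{|E(R)|}6.\qquad∎$$

## 6. Half-integral points: proof of Theorem 1

Fix $t\in[\frac3{11},1]$ and put
$$\eta_1=\frac{1-t}8+\frac t{12},\qquad\eta_2=\frac{3(1-t)}{32}+\frac t6.$$
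Then $\frac1{12}\le\eta_1\le\eta_2$.

**Proposition 12.** *Let $G$ be 4-regular and 4-edge-connected, with a pairing $\sigma_v$ at each vertex. There is a symmetric random even subgraph $B$, $\sigma_v$-biased at every $v$, with the following property. Let $P$ equal $B$ with probability $t$ and $U(G)$ otherwise. Then $P$ has a connector with marginals at most $\eta_2$ on all edges, and at most $\eta_1$ on edges that have a parallel copy.*

*Proof.* We use induction on the number of vertices. If there are two, choose two of the three bits, including those of the given pairings. Make them independent with mean $\frac23$, and choose uniformly between the two resulting complementary subgraphs. Then $P$ is empty with probability at most $\frac18$. Adding a uniformly random edge in that event gives marginals at most $\frac1{32}$.

Otherwise choose a minimal set $S$ with $|S|\ge2$ and $d(S)=4$. One exists, because the complement of a vertex qualifies. Both $S$ and its complement are connected. Let $G'$ be obtained by contracting $S$ to a vertex $s$. Let $Q$ be obtained by contracting the complement of $S$ to a root $r$. Both graphs are 4-regular and 4-edge-connected, and $Q$ is prime by minimality.

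Lemma 10 supplies a pairing $\sigma_r$ of $\delta(S)$. Use it at $s$, and apply induction to $G'$ to obtain $B'$. Extend the law of $B'\cap\delta(S)$ to $Q$ by Lemma 10. Glue the two random subgraphs so that they agree on $\delta(S)$ and are conditionally independent given their common edges. The result $B$ is even and symmetric, and it has the required bias at every vertex.

The restrictions of $U(G)$ to $G'$ and $Q$ are uniform. So the restrictions of $P$ are the corresponding mixtures, and induction supplies a connector in $G'$. It remains to supply a connector in $G[S]=Q-r$, since the union of the two is a connector in $G$.

Suppose $Q$ is the doubled triangle. Its two edges inside $S$ are both absent with probability $\frac14$ under $U$. Under $B$, their parity is $\beta_{\sigma_r}$, so by symmetry they are both absent with probability $\frac16$. Adding one of them uniformly at random when both are absent gives marginals $\eta_1$.

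Suppose $Q$ is simple. Let $R$ be a quotient of $Q-r$ with at least two vertices and no cut vertex. Restoring $r$ gives a prime quotient of $Q$. This quotient is either $Q$ itself or has a vertex of degree at least 6, so it is not the doubled triangle. Proposition 7 and Lemma 11 give $\mathbb E\,\kappa^R(P)\le\eta_2|E(R)|$. Lemma 4 supplies the connector.

Finally, parallel edges of $G$ either remain parallel in $G'$ or lie inside $S$. In the latter case $Q$ is the doubled triangle. So they receive the bound $\eta_1$ in both cases. ∎

*Proof of Theorem 1.* Take $2x_e$ copies of every edge $e$. This multigraph is 4-regular and 4-edge-connected. Apply Proposition 12 with arbitrary pairings.

Every copy lies in $P$ with probability $\frac12$. An edge with $x_e=1$ is therefore used at most $1+4\eta_1=\frac32-\frac t6$ times in expectation. An edge with $x_e=\frac12$ is used at most $\frac12+2\eta_2=\frac12(\frac{11}8+\frac{7t}{24})$ times. ∎

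## 7. Cyclic points: proof of Theorem 2

For $\theta=\frac12$, apply Theorem 1 with $t=\frac37$. This gives $s=\frac1{14}$.

Now let $\theta<\frac12$. We may assume $x$ is not a Hamiltonian cycle. Suppressing the vertices of degree 2 in the support gives a cubic multigraph $G$ in which every cut has value at least 2. Its edges form three perfect matchings $W,H,L$, with values $1,1-\theta,\theta$ respectively.

A cut $\delta(X)$ meets each matching in a number of edges congruent to $|X|$ modulo 2. Hence there are no bridges, every 2-edge cut lies in $W$, and every 3-edge cut has one edge from each matching.

**Lemma 13.** *For every such $G$ and every $e^*\in W$, there is a random tour with the following properties.*

1. *Each edge of $W$ is used once or twice, with mean $\frac32-\frac{\theta(1-2\theta)}2$.*
2. *Every other edge $e$ has mean multiplicity $\frac32x_e$.*
3. *The tour stays connected after all copies of $e^*$ are deleted.*

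*Proof.* **Reduction of 2-edge cuts.** Given a 2-edge cut, delete it and close each side with a new $W$-edge. Both smaller graphs satisfy the hypotheses. Apply induction to each, distinguishing $e^*$ if it is present and the new edge otherwise. Couple the two tours so that the new edges have equal multiplicity, and give both cut edges that multiplicity.

Degrees remain even. If $e^*$ lies within one side, the other side is connected without its new edge and can replace the new edge of the first side. If $e^*$ lies in the cut, both sides are connected and are joined by the other cut edge. So all three properties persist. We may now assume that $G$ is 3-edge-connected.

**A random connected subgraph.** Let $r$ be an end of $e^*$, and put $\mathcal L=\{S\subseteq V-r:d(S)=3\}$. This family is laminar, since 3-edge cuts do not cross. It contains $V-r$ and all its singletons.

Properly 2-colour the even cycles of $H\cup L$. For $S\in\mathcal L$, the matching $H$ pairs up all but one vertex of $S$, and so does $L$. Thus both fractional edges of $\delta(S)$ enter $S$ at vertices of its majority colour. Call this the colour of $S$.

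Fix a colour $i$. We construct a random edge set $T$ with marginals $x$ such that every $T[S]$ with $S\in\mathcal L$ is connected. In addition, for each $S$ of colour $i$, the set $T$ will contain exactly one fractional edge of $\delta(S)$.

At $r$, take $e^*$ and exactly one fractional edge, with probabilities given by $x$. Then process the non-singleton sets $S\in\mathcal L$ from the top down. Let $R_S$ be $G[S]$ with the children of $S$ contracted. Every child has cut value 2, so any $k$ children span value at most $k-1$ in $R_S$, with equality for the set of all children. Hence $x$ restricts to a point of the spanning tree polytope of $R_S$.

The three edges of $\delta(S)$ meet different children, by 3-edge-connectivity. Form pairs of edges in $R_S$ as follows.

- For each child of colour $i$ whose two fractional edges lie inside $S$, pair those two edges.
- If $S$ has colour $i$, let $h\in H$ and $\ell\in L$ be its fractional boundary edges. Let $\ell'$ be the $L$-edge of the child meeting $h$, and let $h'$ be the $H$-edge of the child meeting $\ell$. Pair $h'$ with $\ell'$.

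Every pair has value 1. The pairs are disjoint, because each fractional edge of $R_S$ meets exactly one child of colour $i$.

Add to $T$ a spanning tree of $R_S$ given by (T4). If $S$ has colour $i$, then $T$ already contains exactly one of $h,\ell$. Couple the new tree to the earlier choices so that $\ell'\in T$ exactly when $\ell\in T$. This is possible because both events have probability $\theta$. Every child of colour $i$ now has the required property.

Choose $i$ uniformly at random. If $S$ has the other colour, then $|T\cap\delta(S)|$ is odd only if its $L$-edge is present or its $H$-edge is absent. This has probability at most $2\theta$. Overall, each 3-edge cut is odd in $T$ with probability at most $\theta$.

Call $e\in W$ *good* if all 3-edge cuts containing it are even in $T$. The sets $S\in\mathcal L$ with $e\in\delta(S)$ form at most two chains, one for each end of $e$. If $S\subsetneq S'$ lie in one chain, the connectivity of $T[S']$ forces a fractional edge of $\delta(S)$ into $T$. The expected number of such edges is 1, so there is always exactly one. Only the largest set of each chain can therefore be odd, and $\Pr[e\text{ is good}]\ge1-2\theta$.

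By discarding good edges at random, choose a set $M$ of good edges with $\Pr[e\in M]=1-2\theta$ for all $e\in W$.

**Parity correction.** Put $z=\frac12x-\frac\theta2\chi^M$, and let $O$ be the set of odd-degree vertices of $T$. We check (T1). Since $z\le\frac12$, its inequalities hold on every cut of $z$-value at least 1. This includes all cuts avoiding $M$.

Consider a cut meeting $M$, with $w,h,l$ edges in $W,H,L$ respectively. The number $w+h$ is positive and even. If the cut has at least four edges, then either $w+h\ge4$, or $w+h=2$ and $l\ge2$. In both cases its $z$-value is at least
$$\tfrac12\bigl((1-\theta)(w+h)+\theta l\bigr)\ge1.$$

If the cut has three edges, it is even in $T$, so only odd sets $F$ occur in (T1). Its $z$-values are $\frac{1-\theta}2,\frac{1-\theta}2,\frac\theta2$. Each is at most the sum of the other two, which handles $|F|=1$. The case $|F|=3$ follows from $z\le\frac12$.

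So there is a random edge set $J$ with odd-degree set $O$ and conditional marginals $z$. The tour $T+J$ has the required means. It stays connected without $e^*$, because $T[V-r]$ is connected and $T$ has a fractional edge at $r$. ∎

Every $W$-edge is used in Lemma 13, so we may restore the suppressed vertices. This proves Theorem 2 for $\theta\le\frac13$.

Finally, let $\frac13<\theta<\frac12$. We claim that replacing $\theta$ by $\frac13$ or by $\frac12$, on the same three matchings, preserves the cut constraints. A cut of odd size has an edge of each matching, so its value is at least 2. The same bound holds for an even cut that meets $W$, or that meets both $H$ and $L$. By parity and the feasibility of $x$, a cut contained in $H$ has at least four edges, and a cut contained in $L$ has at least six. This proves the claim.

Thus $x$ is a convex combination of a $\frac13$-cyclic point and a $\frac12$-cyclic point with the same edges of value 1. Interpolating between their savings $\frac1{18}$ and $\frac1{14}$ gives $s(\theta)=\frac{1+4\theta}{42}$. ∎
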